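\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\imp}{\mathrm{imp}}

\title{Lift-and-Round to Break the Logarithmic Barrier\\ for the Santa Claus Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Santa Claus problem, indivisible items are distributed among players with arbitrary additive valuations, and the smallest value received by a player is to be maximized. We give a randomized $(\log\log n)^{O(1)}$-approximation algorithm that runs in time $n^{O(\log n)}$. The best previous guarantee in quasi-polynomial time was polylogarithmic (Chakrabarty, Chuzhoy and Khanna, \emph{FOCS}, 2009), and a bound like ours was known only for special cases (Bamas and Rohwedder, \emph{STOC}, 2023). We solve a lift-and-project relaxation and round it by choosing one option from each of many pairs. Two new operations control the resulting congestion: one reroutes long exchange paths through hubs, and the other folds $O(\log n)$ layers of a solution into $O(\log\log n)$ layers.
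\end{abstract}

\section{Introduction}

An instance of the Santa Claus problem, also called max-min allocation, has a set $P$ of players, a set $I$ of items, and a value $v_{ij}\ge 0$ of each item $j$ to each player $i$. We seek disjoint sets $S_i\subseteq I$ that maximize $\min_{i\in P}\sum_{j\in S_i}v_{ij}$. Let $n=|P|+|I|$.

This is the max-min counterpart of makespan minimization on unrelated machines, and the two problems are linked by reductions~\cite{BLMRS}. The \emph{restricted} case, where $v_{ij}\in\{0,v_j\}$, is understood up to a constant factor. Bansal and Sviridenko~\cite{BS} introduced the configuration LP for it, and later work gave constant bounds on the integrality gap~\cite{Feige,AFS} and constant-factor algorithms~\cite{HSS,AKS,CM,DRZ}.

For arbitrary values much less is known. It is NP-hard to beat the factor $2$~\cite{BD}. The configuration LP has a polynomial gap~\cite{BS}, which was nearly matched by Asadpour and Saberi~\cite{AS}. In 2009, Bateni, Charikar and Guruswami~\cite{BCG} used a lifted LP to obtain a polylogarithmic approximation in quasi-polynomial time for a special case, the max-min degree arborescence problem. Chakrabarty, Chuzhoy and Khanna~\cite{CCK} obtained such a guarantee for all instances. Their result has been extended to submodular valuations~\cite{BMR}, and it is still the bound quoted for additive valuations (see, e.g.,~\cite{SST}). Bamas and Rohwedder~\cite{BR} improved the ratio for arborescences to $(\log\log n)^{O(1)}$, which left open whether the general problem admits the same improvement.

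\paragraph{Our Results:} We answer this question affirmatively.

\begin{theorem}\label{thm:main}
There is a randomized $O((\log\log n)^{80})$-approximation algorithm for the Santa Claus problem with arbitrary additive valuations. Its expected running time is $n^{O(\log n)}$ times a polynomial in the input length.
\end{theorem}

Remark: The guarantee holds on every run, and the exponent is far from optimized. We obtain neither a constant factor nor polynomial running time.

Our approach resembles the plan that Bansal, Srinivasan and Svensson~\cite{BSS} used for weighted completion time: (i) lift the relaxation until it describes how assignments are correlated, and (ii) round with strong negative correlation inside small groups, while keeping correlation elsewhere under control. Their rounding theorem does not apply here, since one of our decisions commits an entire tree of players. Both steps therefore take a different form.

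\vspace{2mm}
\noindent{\bf The Lifted Formulation:}
Logarithms are to base $2$, and we assume that $n$ exceeds a sufficiently large constant. Set
\[
\lambda=\lceil\log\log n\rceil,\qquad \gamma=\lambda^{-14},\qquad \theta=\lambda^{-30},\qquad \nu=\lambda^{-80}.
\]
Scale the values so that the target is $1$. Item $j$ is \emph{big} for player $i$ if $v_{ij}\ge\nu$, and \emph{small} otherwise. Fix a matching $M$ of players to big items, and call the player matched to an item its \emph{owner}.

A \emph{route} is a sequence of distinct items, in which each item after the first is big for the owner of the preceding one. A player can take the first item of a route if the owners along it each move to the next item. The route is \emph{closed by} $B\subseteq P$ if its last item is unmatched or has its owner in $B$. In the latter case the owner must be satisfied with small items, which requires further routes. Solutions thus consist of trees of routes. As in~\cite{BCG,CCK}, our relaxation conditions on the ancestors in such a tree.

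\vspace{2mm}
\noindent{\bf The Rounding Algorithm:}
The relaxation yields a \emph{forest} of the following kind. Its roots are called \emph{groups}. Its other vertices are called \emph{nodes} and are labelled by players. Each edge $e$ has a \emph{mass} $\mu_e>0$ and a \emph{layer} in $\{0,\dots,H\}$. It leaves a group or a node, and it either enters a node, its \emph{head}, or is headless. A node has the layer of the edge entering it.

The edges leaving a group lie in one layer, which may be any layer, and they carry no routes. An edge $e$ leaving a node of layer $s$ with label $i$ lies in layer $s+1$. It carries a route whose first item is small for $i$, and $v_e$ denotes the value of that item to $i$. If $e$ has a head, the label of the head owns the last item of the route. The \emph{value} of a node entered by $f$ is $\sum_e v_e\mu_e/\mu_f$, summed over the edges leaving the node. The forest is \emph{regular} if:
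\begin{compactitem}
\item[(F1)] the edges of each group have masses in $[\log^{-7}n,\theta]$ and total mass at least $\gamma$;
\item[(F2)] $\mu_e/\mu_f\in[\log^{-7}n,1/2]$ whenever $e$ leaves the head of $f$;
\item[(F3)] in each layer, the edges whose routes contain a given item have total mass at most $1$;
\item[(F4)] for every edge $f$ and $d\ge1$, the descendants of $f$ that lie $d$ layers below $f$ and whose routes contain a given item have total mass at most $2^{-d}\mu_f$.
\end{compactitem}
Condition (F4) is the information supplied by the lift.

We round the layers from the top. We repeatedly pair up edges, delete one edge of each pair, and nearly double the other together with its subtree. The choice within a pair is perfectly negatively correlated, different pairs are independent, and (F4) limits the effect of one pair on any item.

Two difficulties remain. A long route is likely to meet some overloaded item, so we cut it at a \emph{hub} and let it continue along a fractional flow that is never rounded. Also, a large subtree can interfere with arbitrarily many small ones, which defeats the usual local lemma. We resolve each conflict against the subtree that suffers less from it, and use a weighted local lemma. The outcome is the following theorem.

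\begin{theorem}\label{thm:round}
Let $F$ be a regular forest with layers $0,\dots,H$ in which every node outside layer $H$ has value at least $q\ge24\nu$. In expected time $\mathrm{poly}(n,|F|)\,\lambda^{O(H)}$ one can find, for each $s$, a set $B_s$ of labels of nodes in layer $s$, and for each $s\ge1$, a family $\mathcal R_s$ of weighted routes assigned to players of $B_{s-1}$, such that:
\begin{compactenum}[(a)]
\item every group of layer $s$ has an edge whose head is labelled by a player of $B_s$;
\item the routes of $\mathcal R_s$ assigned to $i\in B_{s-1}$ start at items that are small for $i$, and the weighted sum of the values of these items is at least $\theta q/12$;
\item each route of $\mathcal R_s$ is closed by $B_s$ or has the same last item as a headless edge of $F$ in layer $s$;
\item the routes of $\mathcal R_s$ that contain any given item have total weight at most $\lambda^6$.
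\end{compactenum}
\end{theorem}

\noindent{\bf Folding the Layers:}
Adding up the layers would still cost a factor $H=\Theta(\log n)$. Bamas and Rohwedder~\cite{BR} observed that thinning a tree by a constant factor per layer offsets polylogarithmic congestion within $O(\log\log n)$ layers. We use this observation in a second application of Theorem~\ref{thm:round}. We split the solution into blocks of $O(\log\log n)$ layers, round all blocks together, and attach the rounded top of each block to the bottom of the preceding one.

\section{Preliminaries and Lower Bounds}\label{sec:prelim}

By trying powers of two as the target, it suffices to find an allocation of value $\nu$ or to certify that none of value $1$ exists. We write $z(S)=\sum_{i\in S}z_i$.

\vspace{2mm}
\noindent{\bf Clustering a fractional matching:}
The next lemma is due to Bansal and Sviridenko~\cite{BS}. We include a proof along the lines of~\cite{CKL}.

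\begin{lemma}\label{lem:cluster}
Let $x$ be a fractional matching in a bipartite graph that covers each left vertex $i$ to an extent of at least $1-z_i$. In polynomial time one can find vertex-disjoint subtrees, called \emph{clusters}, and a matching that avoids them and covers all other left vertices. In each cluster, the right vertices have degree $2$ and the left vertices have total $z$-value at least $1/2$. Consequently, after any one left vertex is removed from each cluster, all remaining left vertices can be matched.
\end{lemma}

\begin{proof}
Cancel cycles until the support of $x$ is a forest, and root each nontrivial tree at a left vertex. Delete each edge of value at most $1/2$ from a right vertex to a child. Every right vertex now has degree at most $2$.

If a component has a right vertex of degree $1$, match each left vertex to its neighbor in the direction of that vertex. Any other component with $k\ge1$ left vertices has $k-1$ right vertices, and we declare it a cluster. Among its left vertices only the top one has lost an edge, so their total $z$-value is at least $k-\frac12-(k-1)$. For the last statement, match each left vertex of a cluster to its neighbor in the direction of the removed vertex.
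\end{proof}

Let $Z$ be the polyhedron of vectors $z\in\mathbb R^P_{\ge0}$ for which some fractional matching of players to big items covers each player $i$ to an extent of at least $1-z_i$.

\begin{lemma}\label{lem:matching}
Given $z\in Z$, one can find in polynomial time a matching $M$ of players to big items and disjoint \emph{demand sets} $G\subseteq P$, each with $z(G)\ge1/16$, such that the following holds. If $B\subseteq P$ meets every demand set, then every unmatched player outside $B$ has two routes that start at items big for it and are closed by $B$. All these routes are pairwise disjoint.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cluster}, and view each cluster as a tree on its set $C$ of players. Choose $s\in C$ so that every component of $C-s$ has $z$-value at most $z(C)/2$. Leave $s$ unmatched and match the other players towards $s$.

If $z_s\ge z(C)/4$, make $\{s\}$ a demand set. Otherwise split the components of $C-s$ into two demand sets of $z$-value at least $z(C)/8$ each. For the first set, take a single component if one is large enough, and add components greedily if not. The tree paths from $s$ to a member of $B$ in each set give the two routes.
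\end{proof}

\noindent{\bf From weighted routes to disjoint routes:}
We use the slot construction of Shmoys and Tardos~\cite{ST}.

\begin{lemma}\label{lem:integral}
Consider weighted routes, each assigned to a player and closed by $B'$, with total weight at most $1$ on every item. Suppose that each player of $B$ has routes starting at small items of weighted value at least $q$, and each player of $S\subseteq P\setminus B$ has routes of total weight $1$ starting at big items. Then one can efficiently find disjoint routes closed by $B'$ whose first items give value at least $q-\nu$ in small items to each player of $B$, and a big item to each player of $S$.
\end{lemma}

\begin{proof}
Sort the routes of each $i\in B$ by nonincreasing value of the first item. Divide them into consecutive slots of weight $1$, and discard the last slot if it is incomplete. Give each player of $S$ one slot. The routes form a flow that sends one unit from each slot to the items that are unmatched or owned by $B'$, with unit item capacities. Take an integral flow in the same network. The item chosen by a slot of $i\in B$ is worth at least the weighted value of the next slot. So $i$ loses at most the value of its first slot, which is at most $\nu$.
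\end{proof}

\noindent{\bf The need for lifting:}
A few rounds of lifting do not suffice for our purpose. Bamas~\cite{Bamas} showed that the natural LP for the arborescence case retains a polynomial gap after one round of the Sherali--Adams hierarchy. Our relaxation has logarithmic depth.

\vspace{2mm}
\noindent{\bf Limitation of rounding along fixed routes:}
Suppose that each of $m$ players must choose one of $m$ routes. There is an item for each function $\phi:[m]\to[m]$, and route $a$ of player $i$ visits all items with $\phi(i)=a$. Weight $1/m$ on every route puts weight $1$ on every item. Yet for every integral choice, one item lies on all $m$ chosen routes, and $m=\Theta(\log n/\log\log n)$. No correlation among the choices can prevent this, so the rounding must change the routes.

\section{The Lifted Relaxation}\label{sec:lp}

Fix a matching $M$ of players to big items, and let $T=\lfloor\log n\rfloor+1$. A \emph{chain} of length $t\in\{0,\dots,T\}$ is a sequence $\pi=(i_0,j_1,i_1,\dots,j_t,i_t)$ in which $j_k$ is small for player $i_{k-1}$. For $t\ge1$, the last entry $i_t$ may be the symbol $\bot$ instead of a player, and it must be $\bot$ if $t=T$.

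Each chain has a variable $x_\pi\ge0$. If $t\ge1$, it also has a flow of value $x_\pi$ in the digraph on the items whose paths are the routes. This flow goes from $j_t$ to the item owned by $i_t$, or to the unmatched items if $i_t=\bot$. If there is no such item, then $x_\pi=0$. Let $f_\pi(y)$ be the amount of this flow that visits item $y$. We add an empty chain of length $-1$ with $x_\emptyset=1$, and write $\pi\prec\pi'$ if $\pi$ is a proper prefix of $\pi'$. For $z\in\mathbb R^P$, the system $\mathrm{LP}(M,z)$ is
\begin{align}
x_{(i)}&\ge z_i-\tfrac1{100n} &&\text{for all } i\in P,\label{lp1}\\
\sum_{j,i'}v_{ij}\,x_{(\pi,j,i')}&\ge x_\pi/2 &&\text{for all chains $\pi$ ending in a player $i$},\label{lp2}\\
\sum_{\pi'\succ\pi\text{ of length }t}f_{\pi'}(y)&\le x_\pi &&\text{for all $\pi$ (including $\emptyset$), $t\ge1$ and $y\in I$}.\label{lp3}
\end{align}
It has size $n^{O(\log n)}$.

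\begin{lemma}\label{lem:valid}
Fix an allocation of value $1$, and let $B^*$ be the set of players that receive no big item in it. If $\mathbf 1_{B^*}\le z\le \mathbf 1_{B^*}+\frac1{100n}\mathbf 1$, then $z\in Z$ and $\mathrm{LP}(M,z)$ is feasible for every $M$.
\end{lemma}

\begin{proof}
Choose a big item $b(i)$ in the bundle of each $i\notin B^*$. These items show that $z\in Z$.

From each item allocated to a player of $B^*$, follow the map $j\mapsto b(\text{owner of }j)$ as long as it is defined. This map is injective, and the starting items are outside its image. We therefore obtain disjoint routes closed by $B^*$. Draw an arc from $i$ to $i'$ if a route of $i$ ends at the item owned by $i'$. All in-degrees are at most $1$.

Delete one route on each cycle, which leaves a forest. Then let each player delete the route to a child with the largest subtree, if it has a child. Every remaining child has a subtree of at most half the size of its parent's, measured before these last deletions. So each directed path has at most $\log n$ arcs. Each player of $B^*$ keeps value at least $1-2\nu\ge1/2$.

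Set $x_\pi=1$ if $\pi$ starts in $B^*$ and follows remaining routes, and let its flow be the last of these routes. Set all other variables to zero. Constraints \eqref{lp1} and \eqref{lp2} hold. Constraint \eqref{lp3} holds because each item lies on at most one route, and each route ends at most one such chain of a given length.
\end{proof}

The matching of Lemma~\ref{lem:matching} depends on $z$, while the LP depends on the matching. We resolve this by the round-or-cut method (see, e.g.,~\cite{ASS}).

\begin{lemma}\label{lem:solve}
In time $n^{O(\log n)}$ times a polynomial in the input length, one can either certify that no allocation has value $1$, or find $z\in Z$ and a solution of $\mathrm{LP}(M,z)$, where $M$ is the matching that Lemma~\ref{lem:matching} produces for $z$.
\end{lemma}

\begin{proof}
Run the ellipsoid method on $z$, starting from a ball containing $[0,2]^P$. If $z\notin Z$, separate $z$ from $Z$. Otherwise compute $M$ and solve $\mathrm{LP}(M,z)$. If this system is infeasible, Farkas' lemma separates $z$ from all $z'$ for which $\mathrm{LP}(M,z')$ is feasible. When an allocation of value $1$ exists, no cut removes a point of the box in Lemma~\ref{lem:valid}. That box has volume $(100n)^{-|P|}$, so polynomially many iterations suffice.
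\end{proof}

\subsection{From the relaxation to a regular forest}

\begin{lemma}\label{lem:forest}
From the output of Lemma~\ref{lem:solve} one can construct, in expected time $n^{O(\log n)}$, a regular forest with layers $0,\dots,T$ and the following properties. For each demand set $G$, it has a group in layer $0$ whose heads are labelled by players of $G$. Every node has value at least $1/16$, there are no nodes in layer $T$, and the routes of headless edges end at unmatched items.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log^6n\rceil$. To \emph{sample} an object of weight $a$ means to create $\lfloor\ell a\rfloor$ or $\lceil\ell a\rceil$ edges for it, with expectation $\ell a$. All such choices are independent.

For each demand set, sample each of its players $i$ with weight $x_{(i)}$. The resulting edges form a group, and their heads correspond to the chains $(i)$. At a node corresponding to $\pi$, decompose the flow of each chain $(\pi,j,i')$, divided by $x_\pi$, into weighted routes, and sample these routes. Each new edge has a head corresponding to $(\pi,j,i')$, unless $i'=\bot$. The forest has size $n^{O(\log n)}$. For now, give each edge in layer $s$ the mass $\ell^{-s-1}$.

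Fix an edge $f$, a deeper layer $t$ and an item $y$. Let $L_t$ be the total mass of the descendants of $f$ in layer $t$ whose routes contain $y$, divided by $\mu_f$. For each layer $s<t$ from that of $f$ onwards, let $L_s=\sum_e(\mu_e/\mu_f)c_e$. Here $e$ ranges over the edges of layer $s$ in the subtree of $f$ that have heads, and $c_e\le1$ is the left side of \eqref{lp3} for the chain $\pi$ of the head, divided by $x_\pi$.

The first of these quantities is at most $1$. Given the layers up to $s$, the variable $L_{s+1}$ has mean at most $L_s$ and is a sum of independent terms in $[0,1/\ell]$. If $L_s\le2$, the Chernoff bound gives $L_{s+1}\le L_s+1/(T+1)$, except with probability $\exp(-\Omega(\log^4n))$. A union bound shows that, with high probability, $L_t\le2$ for all $f$, $t$ and $y$.

Starting from the empty chain, the same argument bounds the total mass on each item in each layer by $2$. By \eqref{lp1}, \eqref{lp2} and the Chernoff bound, with high probability all groups have mass at least $1/40$ and all nodes have value at least $1/4$. Repeat until all these bounds hold. Multiplying the masses in layer $s$ by $4^{-s}$ then gives (F1)--(F4) and node values of at least $1/16$.
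\end{proof}

\section{Rounding a Forest with Negatively Correlated Pairs}\label{sec:round}

This section proves Theorem~\ref{thm:round}. We use the additional parameters
\[
\eps=\lambda^{-3},\qquad \Lambda=\lambda^3,\qquad K=\lambda^{10},\qquad \rho=2/(1+\eps).
\]
We first prove two lemmas, then describe the algorithm, and finally analyze it.

\subsection{Two tools}

The first lemma is an instance of the partial resampling idea of Harris and Srinivasan~\cite{HS}. We give a direct proof, using the resampling table of Moser and Tardos~\cite{MT} and the counting method of Kolipaka and Szegedy~\cite{KS}.

\begin{lemma}\label{lem:lll}
Let $V$ be a finite set of independent fair coins. Consider finitely many events $A$, each with a probability $p_A$, a weight $w_A\ge0$, a set $V_A\subseteq V$ of coins that determines it, and a designated \emph{payer} in $V_A$. Suppose that for some $\sigma\in(0,1]$,
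\[
\sum_{A:\,g\in V_A}2w_Ap_A(1+\sigma)^{|V_A|}\le\sigma\qquad\text{for all }g\in V.
\]
Then, with $O(|V|)$ resamplings in expectation, one can find an outcome in which the occurring events paid by any one coin have total weight less than $1$.
\end{lemma}

\begin{proof}
Toss all coins. While some coin violates the conclusion, take the first such coin, choose one of the occurring events that it pays with probability proportional to the weights, and resample the coins of that event. An event $A$ is chosen with conditional probability at most $w_A$. We read all tosses from a table fixed in advance.

Consider the first $N$ resamplings. Give a resampling level $1$ if it shares no coin with an earlier one. Otherwise its level is one more than the largest level of an earlier resampling with which it shares a coin. Let $I_k$ be the set of events resampled at level $k$. The events in $I_k$ use disjoint sets of coins, and each event in $I_{k+1}$ shares a coin with an event in $I_k$. Call any sequence of nonempty sets with these two properties a \emph{pattern}.

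The pattern determines the order of any two resamplings that share a coin. It thus determines the table entries on which each resampled event occurred, and these entries are distinct. So the table is compatible with the pattern with probability $\prod p_A$, where the product is over all $N$ events.

For a fixed table, at most one sequence of choices produces a given pattern. Indeed, at the first difference between two sequences, the same payer chooses different events, and the pattern determines the ordered list of events of each payer. Hence a pattern arises with probability at most $\prod w_Ap_A$.

Put $a_A=2w_Ap_A$ and $b_A=a_A(1+\sigma)^{|V_A|}$. We claim that the sum of $\prod a_A$ over the patterns with first set $I$ is at most $\prod_{A\in I}b_A$. This follows by induction on a bound for the number of levels. Each event in the second set $I'$ can be charged to a distinct coin of $I$, so
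\[
\sum_{I'}\prod_{A\in I'}b_A\le\prod_{A\in I}\prod_{g\in V_A}\Big(1+\sum_{A':\,g\in V_{A'}}b_{A'}\Big)\le\prod_{A\in I}(1+\sigma)^{|V_A|},
\]
where $I'=\emptyset$ is included. In the same way, the sum over all first sets is at most $(1+\sigma)^{|V|}$. The probability of $N$ or more resamplings is therefore at most $2^{|V|-N}$.
\end{proof}

The second lemma chooses the places at which routes are cut. Different routes may visit the same items in different orders. If routes are viewed as voters who rank items, the lemma is a local version of the approximately stable committees of Jiang, Munagala and Wang~\cite{JMW}. Like their argument, ours starts from the minimax theorem.

\begin{lemma}\label{lem:hubs}
Consider routes $Q$ with masses $\mu_Q\ge2^{-50\lambda^2}$ and total mass at most $\Lambda$ on every item. In expected polynomial time one can find a set $Y$ of items, and for each $y\in Y$ a set of routes through $y$ that \emph{support} it, such that:
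\begin{compactenum}[(i)]
\item the routes supporting any $y\in Y$ have total mass at least $1/8$;
\item each route supports at most $K$ items of $Y$;
\item if every route that meets $Y$ is cut just before its first item in $Y$, the mass remaining on any item is at most $1$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the polytope of nonnegative vectors $(p,r)$, indexed by items $y$ and by pairs $(Q,y)$ with $y\in Q$, that satisfy
\[
r_{Qy}\le p_y,\qquad \sum_{Q\ni y}\mu_Qr_{Qy}\ge p_y/4,\qquad \sum_{y\in Q}r_{Qy}\le4\Lambda.
\]
Write $Q[y]$ for the prefix of $Q$ up to and including $y$. We claim that some point of $\mathcal C$ satisfies
\begin{equation}\label{eq:reach}
R_y(p):=\sum_{Q\ni y}\mu_Q\big(1-p(Q[y])\big)^+\le1/2\qquad\text{for all }y.
\end{equation}
The functions $R_y$ are convex. By the minimax theorem, it suffices to achieve $\sum_yw_yR_y\le\frac12\sum_yw_y$ for any given positive weights $w$.

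Start with $p=0$ and let time run. A route $Q$ becomes \emph{saturated} at the time $t_Q$ when $p(Q)$ reaches $4\Lambda$. Increase $p_y$ at rate $w_y$ as long as the unsaturated routes through $y$ have mass at least $1/4$. Let $r_{Qy}$ follow $p_y$ until $Q$ is saturated. This process ends at a point of $\mathcal C$.

The routes that are unsaturated when $p_y$ stops contribute less than $1/4$ to $R_y$. Every other pair $(Q,y)$ has $p_y\ge w_yt_Q$. For a fixed $Q$, the items with $p(Q[y])<1$ have total $p$-value less than $1$. So these other pairs contribute at most $\mu_Q/t_Q$ to $\sum_yw_yR_y$. Since $4\Lambda\le t_Q\,w(Q)$, their contribution over all $Q$ is at most
\[
\frac1{4\Lambda}\sum_Q\mu_Q\,w(Q)\le\frac14\sum_yw_y.
\]
This proves the claim, and linear programming finds such a point.

Say that $Q$ supports $y$ if $r_{Qy}\ge p_y/(8\Lambda)>0$. Every item with $p_y>0$ is then supported by mass at least $1/8$, and the items supported by one route have total $p$-value at most $32\Lambda^2$. If $p(Q)\ge1/2$, let the \emph{front} of $Q$ be its shortest prefix with $p$-value at least $1/2$. By \eqref{eq:reach}, the routes through $y$ with $p(Q[y])<1/2$ have mass at most $1$. Hence (iii) holds whenever $Y$ meets every front.

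It remains to round $p$. Cap its entries at $1$ and let $b=\lceil\log^2n\rceil$. Independently replace each $p_y<1/b$ by $1/b$ with probability $bp_y$, and by $0$ otherwise. There are at most $n2^{O(\lambda^2)}$ routes. So with high probability every front now has $p$-value in $[1/4,3]$, and the items supported by any route have $p$-value at most $64\Lambda^2$. Repeat until this holds.

Put each $y$ into $Y$ independently with probability $\min\{1,\lambda^3p_y\}$. A route \emph{fails} if it has a front that misses $Y$, or if it supports more than $384\Lambda^2\lambda^3\le K$ items of $Y$. This event has probability $\exp(-\Omega(\lambda^3))$. It depends on $O(\Lambda^2b)$ items, each of which lies on $2^{O(\lambda^2)}$ routes. By~\cite{MT}, events of probability at most $\beta$ that each share variables with at most $\Delta$ others can all be avoided in expected polynomial time if $e\beta(\Delta+1)\le1$. Here $\Delta=2^{O(\lambda^2)}$, so we can find $Y$ for which no route fails.
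\end{proof}

\subsection{Algorithm}

The algorithm has \emph{stages} $s=0,\dots,H$, each consisting of two \emph{sweeps}. The first sweep treats the edges of layer $s$ that leave nodes. The second treats the edges of layer $s$ that leave groups, including groups created by the algorithm. We call the edges treated by the current sweep its \emph{top edges}. They and their descendants are \emph{active}.

A sweep runs one \emph{step} for each $\tau=\theta\rho^{-h},\dots,\theta\rho^{-1}$, in this order. Here $h$ is the least positive integer such that all top edges initially have mass at least $\theta\rho^{-h}$. In step $\tau$, layer $s+d$ (for $d\ge0$) is \emph{coarse} if $\tau2^{-d}\ge\log^{-6}n$, and \emph{fine} otherwise. Each step has three phases.

The algorithm creates \emph{hubs}, each belonging to one layer and located at one item. At all times, an edge \emph{leads} to its head, to a hub, or nowhere.

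\paragraph{Phase 1 (Cutting the routes):}
Treat the coarse layers from top to bottom. In each, apply Lemma~\ref{lem:hubs} to the nonempty routes of the currently active edges, and create a new hub at each item of $Y$. For every active edge $e$ of the layer whose route meets $Y$, do the following.
\begin{compactenum}
\item Create \emph{pipes}. A pipe follows the route of $e$ from a new hub to the end, and leads to wherever $e$ leads. The first new hub on the route gets a pipe of capacity $(1-\eps)\mu_e$. In addition, each new hub supported by the route gets a pipe of capacity $\eps\mu_e/K$.
\item Cut the route of $e$ just before its first new hub, let $e$ lead to that hub, and multiply $\mu_e$ by $1-\eps$. The route may become empty, and $v_e$ is unchanged. If $e$ had a head, detach the subtree of the head.
\end{compactenum}
The pipes made from $e$ have total capacity at most the old mass of $e$. At each new hub, decrease the capacities of the pipes leading to heads, by less than $\gamma$ in total, so that their sum is a multiple of $\gamma$. Finally, replace the detached subtrees by the groups of the next claim, placed in the layer being treated.

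\begin{claim}\label{cl:groups}
Let $k=\Lambda/\gamma$. One can form groups of mass at least $\gamma/2$ with the following properties.
\begin{compactenum}[(i)]
\item Each group edge is a copy, without its route, of an edge $e$ whose head was just detached. It carries a copy of the detached subtree, and all masses are $1/k$ times their old values. Each $e$ is copied at most $k$ times.
\item Given one edge from each group, one can find a flow along routes in which each new hub sends the full capacity of its pipes that lead to heads. The flow ends at items owned by the labels of the given heads, and puts at most $\Lambda$ on each item.
\end{compactenum}
\end{claim}

\begin{proof}
Let $\varphi$ be the flow formed by these pipes at full capacity, in units of $\gamma$. Each hub sends an integral amount, and each item $y$ carries $\varphi(y)\le k$. Build a bipartite graph as follows. Its left side has a token for each unit sent by a hub, and vertices $y^{\rm out}_1,\dots,y^{\rm out}_k$ for each item $y$. Its right side has vertices $y^{\rm in}_1,\dots,y^{\rm in}_k$.

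Spread each token of a hub at $y$ evenly over the vertices $y^{\rm in}_t$. Spread the flow on each arc $(y,u)$ evenly over the pairs $(y^{\rm out}_t,u^{\rm in}_{t'})$. Put $1-\varphi(y)/k$ on each pair $(y^{\rm out}_t,y^{\rm in}_t)$. This is a fractional matching that covers all tokens. The uncovered part of $y^{\rm out}_t$ is $1/k$ times the flow that ends at $y$.

Apply Lemma~\ref{lem:cluster} and form one group for each cluster. For every $y^{\rm out}_t$ in the cluster, the group gets a copy of every edge $e$ as in (i) whose old route ends at $y$. The uncovered parts in a cluster sum to at least $1/2$, so the group has mass at least $\gamma/2$.

An edge from each group identifies a vertex $y^{\rm out}_t$ in each cluster. Remove these vertices and match all other left vertices. From each token, follow the matching, continuing from $y^{\rm in}_t$ at $y^{\rm out}_t$. The resulting paths are disjoint and end at removed vertices. Send $\gamma$ along each of them, omitting cycles. Every item carries at most $k\gamma=\Lambda$.
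\end{proof}

\paragraph{Phase 2 (Choosing within pairs):}
At each node or group that top edges leave, sort those top edges that have mass at most $\tau$ by nonincreasing $v_e\mu_e$. For group edges we put $v_e=1$. Pair consecutive edges, and if the last one is left over, delete it with its subtree. Each pair $g$ has a fair coin that chooses one of its edges. We now specify how the coins are set.

Give every paired edge the \emph{importance} $\imp=1$. Let $e$ be a descendant in layer $s+d$ with parent edge $f$. If $e$ contributes a fraction $\xi$ of the value of the head of $f$, put
\[
\imp(e)=\imp(f)\cdot\xi\cdot2^d/\eps.
\]
The edges of layer $s+d$ in the subtree of a paired edge thus have total importance at most $2^{d^2}\eps^{-d}$.

A \emph{resource} is a hub, or an item together with a layer. An edge is \emph{checked} at the hub to which it leads, if any. In a fine layer, it is also checked at all items of its route. For a pair $g$ and a resource $R$, consider the edges in the two subtrees of $g$, including the paired edges, that are checked at $R$. Let $a(g,R)$ be their total mass and $\imp(g,R)$ their total importance. Let $X(g,R)$ be twice the mass of those in the chosen subtree. Then $X(g,R)$ has mean $a(g,R)$ and is at most $2a(g,R)$.

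For each $R$ and each power of two $m$, list the pairs with $a(g,R)\in(m/2,m]$ by nonincreasing $\imp(g,R)$. Let $r=\lceil m^{-1/2}\rceil$. For every window $W$ of $r$ consecutive pairs in this list, define the event
\begin{equation}\label{eq:event}
\sum_{g\in W}X(g,R)>(1+\eps)\sum_{g\in W}a(g,R).
\end{equation}
Its payer is the last pair $g$ of $W$, and its weight is $\imp(g,R)$. Set the coins using Lemma~\ref{lem:lll}. In each pair, delete the unchosen edge with its subtree, and multiply the masses of the chosen edge and its descendants by $\rho$.

\paragraph{Phase 3 (Cleaning up):}
For every occurring event \eqref{eq:event}, \emph{mark} the edges in the chosen subtree of its payer that are checked at $R$. Process each chosen subtree from the bottom up. Delete an edge, with everything below it, if it is marked. Also delete an edge of layer $s+d-1$, where $d\ge1$, if its head has lost more than a fraction $\eps2^{-d}$ of its value in this phase.

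\begin{observation}\label{obs:top}
Phase 3 deletes no top edge.
\end{observation}

\begin{proof}
We show by induction that if $e$ is deleted, the marked edges in its subtree have total importance at least $\imp(e)$. This is clear if $e$ is marked. Otherwise the deleted children of $e$ have total importance more than $\imp(e)$, and the induction applies to them. By Lemma~\ref{lem:lll}, the marked edges in a chosen subtree have total importance less than $1$.
\end{proof}

\subsection{Analysis}

We verify the hypotheses of Lemmas~\ref{lem:lll} and~\ref{lem:hubs} by induction over the steps, and then prove (a)--(d). A copy of a node or edge is regarded as having the history of its original. A layer can be coarse only if $d\le6\lambda$ and $\tau\ge\log^{-6}n$. Hence each layer is coarse in $O(\lambda^2)$ steps altogether.

\begin{observation}\label{obs:mass}
The following hold throughout the algorithm.
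\begin{compactenum}[(i)]
\item Condition (F4) holds, and so does its analogue for the edges leading to a given hub. The ratios in (F2) lie in $[\frac12\log^{-7}n,\frac12]$, and all masses are at most $\theta$.
\item During step $\tau$, every top edge has mass at least $\tau/3$. At the end of its sweep, its mass lies in $[\theta/3,\theta]$.
\item Active edges in coarse layers have mass at least $2^{-50\lambda^2}$, and each sweep has $O(\lambda^2)$ steps.
\end{compactenum}
\end{observation}

\begin{proof}
Phase 2 and Claim~\ref{cl:groups} scale entire subtrees uniformly. The only other change of mass is a factor $1-\eps$ on an edge that is being cut, and that edge is left without descendants. These factors have product at least $(1-\eps)^{O(\lambda^2)}\ge2/3$. The edges leading to a new hub all passed through its item, so the hub inherits (F4). This proves (i).

In a step, a surviving top edge either has mass above $\tau$ after Phase 1, or its mass is multiplied by $\rho$. Apart from the factors $1-\eps$, it therefore enters the next step $\tau'=\rho\tau$ with mass at least $\tau'/\rho\ge\tau'/2$. This proves (ii).

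An active edge in a coarse layer has mass at least $(\tau/3)(\frac12\log^{-7}n)^{6\lambda}\ge2^{-50\lambda^2}$. So the edges of new groups have mass $2^{-O(\lambda^2)}$, and they do not change until their own sweep. All other edges have mass $2^{-O(\lambda)}$ at the start of their sweep. This proves (iii).
\end{proof}

\begin{lemma}\label{lem:condition}
The events \eqref{eq:event} satisfy the hypothesis of Lemma~\ref{lem:lll} with $\sigma=\eps^2/24$.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:event} has mean at least $rm/2$ and independent terms in $[0,2m]$. By the Chernoff bound, $p_A\le\exp(-\eps^2r/12)$, and hence $p_A(1+\sigma)^r\le e^{-\sigma r}$.

For a resource in layer $s+d$, Observation~\ref{obs:mass} gives $a(g,R)\le2\tau2^{-d}$. Every nonempty list thus has $m<4\tau2^{-d}$, and
\[
r\ge r_d:=\big(2^d/(4\tau)\big)^{1/2}\ge 2^{d/2}\lambda^{15}/2.
\]
A pair $g$ lies in at most $r$ windows at $R$. Each of them has weight at most $\imp(g,R)$, because the payer is the least important member of its window. Let $k_d$ bound the number of resources at which an edge of layer $s+d$ is checked. We may take $k_d=1$ for a coarse layer and $k_d=n+1$ for a fine one. Since $re^{-\sigma r}$ decreases for $r\ge1/\sigma$, the sum in Lemma~\ref{lem:lll} is at most
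\[
\sum_{d\ge0}4k_d\,2^{d^2}\eps^{-d}\,r_d\,e^{-\sigma r_d}.
\]
In a fine layer $r_d\ge\frac12\log^3n$, so $k_de^{-\sigma r_d/3}\le1$ in all layers. Also $r_de^{-\sigma r_d/3}\le3/\sigma$ and $\sigma r_d/3\ge2^{d/2}\lambda^8$. The sum is therefore at most
\[
\frac{12}{\sigma}\sum_{d\ge0}2^{d^2}\lambda^{3d}\exp\big(-2^{d/2}\lambda^8\big)\le\sigma.\qedhere
\]
\end{proof}

The \emph{slack} of a hub is the total capacity of the pipes leaving it, minus the masses of the edges and the capacities of the pipes that lead to it.

\begin{lemma}\label{lem:load}
At the end of every step, each hub has nonnegative slack, and the edges of any layer put mass at most $\Lambda$ on each item. The latter bound also holds throughout Phase 1.
\end{lemma}

\begin{proof}
Consider one list at a resource $R$ in layer $s+d$. Call a pair \emph{kept} if it pays no occurring event of this list. Take the last kept pair, remove the window that ends at it, and repeat on the part of the list before that window. This covers all kept pairs, except for at most $r-1$, by disjoint windows for which \eqref{eq:event} fails. So the kept pairs satisfy
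\[
\sum_{g\text{ kept}}X(g,R)\le(1+\eps)\sum_g a(g,R)+2m(r-1)\le(1+\eps)\sum_ga(g,R)+2\sqrt m.
\]
After Phase 3, a kept pair has mass at most $X(g,R)/(1+\eps)$ checked at $R$, and the other pairs have none. Summing over $m$ shows that Phases 2 and 3 increase the mass checked at $R$ by $O(\sqrt{\tau2^{-d}})$. Over all stages, sweeps and steps, these increases total $O(\sqrt\theta)\le\gamma$.

A hub is created with slack at least $\eps/(8K)-\gamma\ge\gamma$. Later executions of Phase 1 do not decrease its slack, since an edge is replaced by pipes or copies whose total is at most its mass. This proves the first statement.

Phase 1 does not increase the mass on any item. In a coarse layer it leaves active mass at most $1$ on each item, so Phase 2 adds at most $1$. The mass on an item in a layer is therefore at most $1+O(\lambda^2)+\gamma\le\Lambda$.
\end{proof}

\begin{lemma}\label{lem:value}
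A surviving node of initial value $q_u\ge24\nu$ has value at least $q_u/4$ at the end of every step. Every group retains an edge.
\end{lemma}

\begin{proof}
Consider a node whose outgoing edges lie in layer $t$. Cuts multiply its value by a factor of at least $1-\eps$ in each of $O(\lambda^2)$ steps. In stage $t-d$, for $d\ge1$, Phase 3 multiplies it by at least $1-\eps2^{-d}$ in each of $O(\lambda^2)$ steps.

In stage $t$ its edges are top edges. Let $c_1\ge c_2\ge\cdots$ be the sorted products $v_e\mu_e$ in Phase 2. Their sum becomes at least
\[
\rho\,(c_2+c_4+\cdots)\ge\frac{(c_1+c_2+\cdots)-c_1}{1+\eps},
\]
and $c_1\le\nu\tau$. By Observation~\ref{obs:top}, Phase 3 causes no further loss. The thresholds $\tau$ of a sweep sum to at most $2\theta$, and the edge entering the node has mass at least $\theta/3$. So the additive loss in value is at most $6\nu$. All multiplicative losses together leave a factor $1-O(\eps\lambda^2)\ge1/2$. The value thus remains at least $q_u/2-6\nu\ge q_u/4$.

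The same calculation with $v_e=1$ shows that each group retains mass at least $\gamma/4-2\theta>0$.
\end{proof}

\noindent{\bf Properties (a)--(d):}
Let $B_s$ be the set of labels of the surviving nodes of layer $s$. Property (a) follows from Lemma~\ref{lem:value}.

To define $\mathcal R_s$, send $\mu_e$ along the route of every surviving edge $e$ of layer $s$ that leaves a node. Then treat the hubs of layer $s$ from the newest to the oldest, and distribute the flow arriving at a hub over its pipes. Pipes that lead to hubs lead to older ones, and all slacks are nonnegative, so no capacity is exceeded. Flow assigned to pipes that lead to heads uses the flow of Claim~\ref{cl:groups}(ii) instead. This is possible because every group retains an edge. Decompose the result into weighted routes, omitting cycles.

The flow of $e$ starts at the first item of its original route. So (b) follows from Lemma~\ref{lem:value} and Observation~\ref{obs:mass}(ii). Property (c) holds by construction. The surviving edges put at most $\Lambda$ on an item. Each of the $O(\lambda^2)$ executions of Phase 1 in the layer adds at most $\Lambda$ through its pipes and at most $\Lambda$ through Claim~\ref{cl:groups}. The total is $O(\lambda^5)\le\lambda^6$, which is (d).

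An edge is copied at most once on account of each layer, because group edges are never cut. The forest therefore grows by a factor of at most $(\Lambda/\gamma+1)^H=\lambda^{O(H)}$. This gives the running time and completes the proof of Theorem~\ref{thm:round}.

We will need two variations, which the same proof covers.

\begin{observation}\label{obs:variations}
\begin{compactenum}[(i)]
\item We may \emph{hide} the routes of layers $1,\dots,D$, that is, treat them as empty. Conditions (F3) and (F4) are then vacuous in these layers, and their edges are never cut. Observation~\ref{obs:mass} and Lemma~\ref{lem:value} still hold, as does (a), and (b)--(d) hold for $s>D$.
\item Between two stages, before stage $H$ begins, we may attach subtrees to the nodes of layer $H$ and add groups in layer $H$. The guarantees extend to the enlarged forest if the new edges satisfy (F1)--(F4), also with respect to their old ancestors, and the nodes they leave have value at least $q$.
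\end{compactenum}
\end{observation}

\begin{proof}
For (i), the algorithm already allows empty routes, and the original routes of a layer are needed only to interpret $\mathcal R_s$ for that layer. For (ii), the addition changes no existing route, mass or slack. The bounds above for a layer or a node use only its state when it is introduced, and then sum over the subsequent steps.
\end{proof}

\section{Rounding the Fractional Allocation}\label{sec:main}

\subsection{Description of Algorithm}

Apply Lemma~\ref{lem:solve}. Unless it certifies that no allocation has value $1$, we obtain a matching $M$, its demand sets, and the forest of Lemma~\ref{lem:forest}.

\vspace{2mm}
\noindent{\bf First rounding:}
Apply Theorem~\ref{thm:round} with $q=1/16$. In each layer, divide the weights by $\lambda^6$ and apply Lemma~\ref{lem:integral}. We obtain sets $B_0,\dots,B_T$, where $B_0$ meets every demand set and $B_T=\emptyset$. For each $t<T$, the players of $B_t$ have disjoint routes closed by $B_{t+1}$, whose first items give each of them value at least
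\[
\frac{\theta}{192\lambda^6}-\nu\ \ge\ q_1:=\lambda^{-37}.
\]
Regard a route of $i\in B_t$ as an edge leaving the node $(t,i)$. Its head is $(t+1,i')$ if $i'$ owns its last item, and it is headless if that item is unmatched. Every node is entered by at most one edge. Call the resulting forest $U$.

\vspace{2mm}
\noindent{\bf Folding Procedure:}
Let $D=\lceil\log T\rceil=O(\lambda)$.
\begin{enumerate}
\item For each multiple $t$ of $2D$ with $0\le t<T$ and each $i\in B_t$, create a group in layer $0$ with $\gamma/\theta$ edges of mass $\theta$. Each of them enters a copy of the first $2D$ layers of the subtree of $(t,i)$ in $U$. Give the edges in layer $s$ mass $\theta2^{-s}$, and hide the routes of layers $1,\dots,D$.
\item Run stages $0,\dots,D$ of the rounding algorithm. For each group $(t,i)$, choose one surviving edge. Let $\Gamma(t,i)$ be the surviving tree below its head, down to layer $D$, with the routes restored.
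\item Every node of layer $2D$ is a copy of some $(t,i)$ with $t$ a multiple of $2D$. Attach a copy of $\Gamma(t,i)$ at this node. For each $i\in B_0$, also create a group in layer $2D$ with $\gamma/\theta$ edges of mass $\theta$, each entering a copy of $\Gamma(0,i)$. Every new edge below layer $2D$ gets half the mass of its parent. Remove the heads of the edges in layer $3D$.
\item Run stages $D+1,\dots,3D$. Let $B$ be the set of labels of the surviving nodes in layers $D,\dots,3D-1$. Let $\mathcal R$ be the union of the resulting families $\mathcal R_{D+1},\dots,\mathcal R_{3D}$.
\end{enumerate}

The hidden layers contribute nothing to $\mathcal R$. Their purpose is to select trees $\Gamma(t,i)$ whose last routes end at unmatched items or at players who are served from layer $D$ onwards.

\subsection{Analysis}

\subsubsection{The folded forest is regular}

\begin{lemma}\label{lem:fold}
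The Folding Procedure meets the requirements of Theorem~\ref{thm:round} and Observation~\ref{obs:variations} with $q=q_1/48$.
\end{lemma}

\begin{proof}
Note that $q_1/48\ge24\nu$. Conditions (F1) and (F2) hold by construction for all edges when they are introduced. The descendants of an edge $f$ that lie $d$ layers below it are copies of distinct edges in one layer of $U$. Their routes are disjoint and their masses are at most $2^{-d}\mu_f$. This gives (F4), both in Step 1 and in Step 3.

For (F3) in Step 1, fix an item and a layer $s>D$. For each $t$, at most one edge in layer $t+s$ of $U$ contains the item, and its copies have total mass at most $\gamma2^{-s}$. The item thus carries mass at most $T\gamma2^{-D}\le\gamma$. All nodes outside layer $2D$ have value at least $q_1/2$.

Now follow one edge of layer $2D$ through Step 2. As long as it is attached to its ancestor in layer $D$, its mass is at most $\theta2^{-D}$ by Observation~\ref{obs:mass}(i). If a cut moves its head into new groups, the copies together have no larger mass. These groups lie below layer $D$, so their subtrees are inactive for the rest of Step 2. Each edge of $U$ had at most $\gamma/\theta$ copies in Step 1. Hence, when Step 3 begins, the edges entering copies of a given node $(t,i)$ in layer $2D$ have total mass at most $\gamma2^{-D}$.

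Fix an item and a layer $2D+s$ with $1\le s\le D$. For each $t$, at most one of the trees $\Gamma(t,i)$ contains the item in its layer $s$, and it does so on one edge only. The attached trees therefore put mass at most $T\gamma2^{-D}\le\gamma$ on the item, and the new groups add at most $\gamma$. This gives (F3) for the new layers.

Finally, by Lemma~\ref{lem:value}, each node of $\Gamma(t,i)$ above layer $D$ has value at least $q_1/8$ after Step 2. The masses in this tree lie in $[\theta/3,\theta]$, so the edges leaving the node satisfy $\sum_ev_e\ge q_1/24$. With the masses of Step 3, its copies have value at least $q_1/48$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:main}: bounding the approximation guarantee}

Property (a), applied to the groups added in Step 3, gives $B_0\subseteq B$. So $B$ meets every demand set.

We claim that every route of $\mathcal R$ is closed by $B$. By (c), it suffices to consider the edges that were headless when they were introduced. Such an edge either ends at an unmatched item, or lies in layer $3D$ and had its head removed in Step 3. In the second case the removed head was a copy of a node in layer $D$ of some $\Gamma(t,i)$. That node survived stage $D$, and later stages delete no node of layer $D$. Its label thus belongs to $B$, which proves the claim.

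By (d), the $2D$ families in $\mathcal R$ put weight at most $2D\lambda^6$ on each item. Divide all weights by $4D\lambda^6$, so that each item carries at most $1/2$. By (b) and Lemma~\ref{lem:fold}, every player of $B$ now has routes of weighted value at least
\[
\frac{\theta q_1}{12\cdot48\cdot4D\lambda^6}\ \ge\ \lambda^{-75}\ \ge\ 2\nu.
\]
Let $S$ be the set of unmatched players outside $B$. Give each of them its two routes from Lemma~\ref{lem:matching}, with weight $1/2$ each. Every item then carries weight at most $1$, and we apply Lemma~\ref{lem:integral} with $B'=B$.

For each of the resulting disjoint routes, give the first item to the player to whom the route is assigned, and give every later item to the owner of the item before it. Matched items that lie on no route stay with their owners. Each player of $B$ receives value at least $2\nu-\nu=\nu$, and each player of $S$ receives a big item. Any other player is matched and is not in $B$, so its item is not the last item of a route. It therefore keeps that item or receives the next one, which is also big for it.

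The allocation has value at least $\nu=\lambda^{-80}$. Both forests have size $n^{O(\log n)}$ and $O(\log n)$ layers, so the expected running time is as claimed. \qed

\end{document}
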